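\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title[Integral cusp forms and quintic fields]{Integral cusp forms on $GL_4$, the exterior square $L$-function, and quintic fields}
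\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field and $\tau$ a unitary cuspidal representation of $GL_4(\bA_F)$ of orthogonal type. We show that if almost all Hecke polynomials of $\tau$ have integer coefficients, then $\tau$ comes from an Artin representation. Nothing is assumed about $F$ or about the archimedean components of $\tau$. Four is the least $n$ for which $GL_n(\bZ)$ has nonsolvable finite subgroups, and the main task is to construct quintic fields with group $A_5$ or $S_5$. Integrality forces a twisted exterior square $L$-function to have a pole. The pole produces a residual representation of $E_8$, and the field is read off from a Fourier coefficient of this representation.
\end{abstract}

\maketitle

\section{Introduction}

Class field theory has two halves. One says that abelian Artin $L$-functions are Hecke $L$-functions. The other, the existence theorem, produces a number field from a prescribed law for the decomposition of primes. Langlands' conjectures extend both halves to higher degree. Over a local field both are theorems, and the correspondence has proved to be very stable under linear algebra. For example, Cogdell, Shahidi and Tsai \cite{CST} showed that the local factors of the exterior and symmetric square $L$-functions of any cusp form on $GL_n$ are Artin factors. They stress that this holds even though few cusp forms are of Galois type.

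This leaves the global question of which cusp forms \emph{are} of Galois type. One expects that a unitary cuspidal representation whose Hecke polynomials have integer coefficients comes from an Artin representation. For holomorphic forms of weight one the Galois representation is obtained by congruences from the cohomology of modular curves \cite{DS}. For Maass forms, or over a general number field, there is no such geometry. Sarnak \cite{Sa} saw that symmetric power $L$-functions can replace it for Maass forms with integer coefficients, and Brumley \cite{Br} extended this to quadratic integers outside $\bQ(\sqrt5)$. The Galois groups in these works are solvable, and the fields ultimately come from class field theory. In the icosahedral case Ramakrishnan \cite{Ra11} and Booker \cite{Bo} derived many consequences of a Galois origin, but did not obtain a field.

Finite subgroups of $GL_n(\bZ)$ are solvable for $n\le3$, whereas $GL_4(\bZ)$ contains $S_5$. In this paper we treat rank four. Write $t_v(\tau)$ for the Satake parameter of $\tau$ at $v$. Recall that $\tau$ is of \emph{orthogonal type} if $L^S(s,\tau,\Sym^2)$ has a pole at $s=1$. For a quintic extension $K/F$ define $\rho_K$ by $\Ind_K^F1=1\oplus\rho_K$.

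\begin{thm}\label{main}
Let $F$ be a number field and $\tau$ a unitary cuspidal representation of $GL_4(\bA_F)$ of orthogonal type. Suppose that $\det(X-t_v(\tau))\in\bZ[X]$ for almost all $v$. Then there is an irreducible Artin representation $\rho:\Gal(\overline F/F)\to GL_4(\bC)$ such that $\rho(\Fr_v)$ is conjugate to $t_v(\tau)$ for almost all $v$. Moreover:
\begin{enumerate}
\item the complete $L$-functions of $\tau$ and $\rho$ agree, and $\tau_v$ is tempered at every place;
\item if the image of $\rho$ is not solvable, then $\rho=\rho_K\otimes\chi$ with $K/F$ quintic and $\chi^2=1$.
\end{enumerate}
\end{thm}

The nonsolvable case rests on an existence theorem. We say that $\tau$ is of \emph{permutation type} if $t_v(\tau)\oplus1$ is conjugate to a $5\times5$ permutation matrix for almost all $v$. This means that almost every Euler factor of $\zeta_F(s)L(s,\tau)$ is that of a quintic \'etale algebra over $F_v$.

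\begin{thm}\label{exist}
Let $\tau$ be a cuspidal representation of $GL_4(\bA_F)$ of permutation type, with central character $\eta$. If $\eta\neq1$, assume that $\tau\not\simeq\tau\otimes\eta$. Then there is a quintic extension $K/F$ such that $\rho_K(\Fr_v)$ is conjugate to $t_v(\tau)$ for almost all $v$, and
\[
\zeta_K(s)=\zeta_F(s)L(s,\tau).
\]
The Galois closure of $K$ has group $A_5$ if $\eta=1$ and $S_5$ otherwise.
\end{thm}

The proof has four steps. First, an inequality between moments of Hecke eigenvalues shows that an integral $\tau$ either is of solvable Galois type, or has a twist for which $L^S(s,\tau\otimes\Lambda^2\sigma)$ has a pole at $s=1$, with $\sigma$ cuspidal on $GL_5$. This is the Langlands--Shahidi $L$-function of the Levi subgroup $A_4+A_3$ of $E_8$, which Kim and Shahidi used for the ninth symmetric power \cite{KS2}. Second, the pole gives a square integrable representation $\Sigma$ of $E_8(\bA_F)$, whose unitarity reduces us to permutation type. Third, $\Sigma$ has a nonzero Fourier coefficient along a rational nilpotent element of type $E_8(a_7)$. The reductive centralizer of this element is a form of $S_5$, and the Galois action on it defines $K$. Finally, a local computation and cyclic base change identify the Frobenius classes of $K$.

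Several ideas here have earlier sources. The use of moments together with integrality is Sarnak's. The relation between quintic fields and the prehomogeneous space of this Levi subgroup is due to Wright and Yukie \cite{WY}. The representation $\Sigma$ is one of the unipotent representations predicted by Arthur \cite{Ar89}. Its analogue for $G_2$ and cubic fields was studied by Gan, Gurevich and Jiang \cite{GGJ}, who start from the field and construct the representation.

We should say what is not proved. We do not treat symplectic type, and we do not prove that a given $\rho_K$ is automorphic. When $\tau=\pi\boxtimes\pi'$ is icosahedral we attach an Artin representation to $\tau$, but not to $\pi$ and $\pi'$ separately. Theorem \ref{main} uses Arthur's multiplicity one theorem for $Sp_4$ \cite{Ar13}, in Lemma \ref{cube} only, and so inherits the hypotheses on the twisted trace formula on which that work rests. Theorem \ref{exist} does not use it.

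\section{Reduction to permutation type}

\subsection{Preliminaries}
For a function $a$ on the finite places put
\[
\bE(a)=\lim_{s\to1^+}\Big(\log\frac1{s-1}\Big)^{-1}\sum_v a(v)q_v^{-s}.
\]
We use cyclic base change and descent \cite{AC} freely, together with the following facts.

\smallskip\noindent{\bf (A)} If $\Pi$ and $\Pi'$ are unitary cuspidal representations of general linear groups, then $\bE\big(\tr t_v(\Pi)\,\overline{\tr t_v(\Pi')}\big)$ is $1$ if $\Pi\simeq\Pi'$ and $0$ otherwise \cite{JS,Sh}, provided that higher prime powers are negligible in the logarithm of the Rankin--Selberg $L$-function. The proviso is clear for tempered Satake parameters. For the symmetric powers in (B) it follows from the bound stated there and the convergence of $L(s,\sigma(\pi)\times\sigma(\pi))$ for $s>1$. We need no other case.

\smallskip\noindent{\bf (B)} Let $\pi$ be a unitary cuspidal representation of $GL_2$ with central character $\omega$. Write $t_v(\pi)=z\diag(x,x^{-1})$. Either $|x|=1$, or $x$ is real and $q_v^{-1/9}\le|x|\le q_v^{1/9}$. The representations $\Ad\pi$, $\Sym^3\pi$ and $\sigma(\pi)=\Sym^4\pi\otimes\omega^{-2}$ are automorphic \cite{KS1,Ki,KS2}. We say that $\pi$ is of \emph{solvable type} if $\sigma(\pi)$ is not cuspidal. In that case $\pi$ corresponds to a dihedral, tetrahedral or octahedral representation of the Weil group \cite[\S3.3]{KS2}. It therefore becomes a sum of two characters after cyclic base changes of degrees $2$ and $3$. If $\pi$ is not of solvable type, then $\Ad\pi$ and $\Sym^3\pi$ are also cuspidal, and such base changes of $\pi$ are not of solvable type.

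By \cite{Ra00}, $\Ad\pi\simeq\Ad\pi'$ only if $\pi'$ is a twist of $\pi$. Also $\pi\boxtimes\tilde\pi'$ is automorphic, and it is cuspidal if $\pi$ and $\pi'$ are neither dihedral nor twists of each other.

\smallskip\noindent{\bf (C)} Let $\tau$ be cuspidal on $GL_4$ of orthogonal type, with central character $\eta$. It descends to a cuspidal representation of the quasi-split $SO_4$ attached to $\eta$ \cite{GRS}. Pull this back to $GSpin_4$ and extend it to $GL_2\times GL_2$, or to $GL_2$ over the quadratic field $E$ of $\eta$ \cite[Ch.~4]{HS}. We find the following at almost all places. If $\eta=1$, then $\tau=\pi\boxtimes\tilde\pi'$, where $\pi$ and $\pi'$ are unitary cuspidal with the same central character. If $\eta\ne1$, then $\tau$ or $\tau\otimes\eta$ is the Asai transfer of a unitary cuspidal $\pi$ on $GL_2(\bA_E)$ whose central character is trivial on $\bA_F^\times$. In this case $\tau_E=\pi\boxtimes\tilde\pi'$, where $\pi'$ is the Galois conjugate of $\tilde\pi$, and again the two central characters agree.

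\subsection{Polar pairs}
A \emph{polar pair} $(\sigma,\tau)$ consists of self-dual cuspidal representations of $GL_5(\bA_F)$ and $GL_4(\bA_F)$, the first with trivial central character, such that:
\begin{enumerate}
\item[(P1)] for almost all $v$, the eigenvalues of $t_v(\tau)$, $t_v(\sigma)$ and $\Lambda^2t_v(\sigma)$ have absolute value at most $q_v^{2/9}$, $q_v^{4/9}$ and $q_v^{6/9}$ respectively;
\item[(P2)] the Euler product $L^S(s,\tau\otimes\Lambda^2\sigma)$ converges absolutely for $\mathrm{Re}(s)>1$ and is unbounded as $s\to1^+$.
\end{enumerate}

The group $S_5$ has two irreducible representations of dimension four: the standard one and its twist by $\sgn$. Both have determinant $\sgn$. Let $V$ be the one singled out in Lemma \ref{stab} below; it will not matter which it is. The next result is proved in Section 4.

\begin{prop}[Rigidity at a Pole]\label{rigid}
Let $(\sigma,\tau)$ be a polar pair. For almost all $v$ the following hold.
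\begin{enumerate}
\item If $\sigma_v$ and $\tau_v$ are tempered, then $t_v(\tau)$ is conjugate to $V(s_v)$ for some $s_v\in S_5$.
\item If all eigenvalues of $t_v(\sigma)$ and $t_v(\tau)$ are real and positive, then they all equal $1$.
\end{enumerate}
\end{prop}

\subsection{Consequences of integrality}
Put
\[
f(X)=X(X-1)(11X^2-70X+120)=11X^4-81X^3+190X^2-120X.
\]

\begin{lemma}\label{ineq}
Let $A,B\ge0$ be real numbers with $A+B=n$ and $AB=m^2$, where $n,m\in\bZ$. Then
\[
m^2(29n-13m^2-45)\le f(A)+f(B).
\]
\end{lemma}

\begin{proof}
The quadratic factor of $f$ is positive. So $f\geq0$ at the nonnegative integers, which settles the case $m=0$. Now let $m\ge1$ and $A\ge B$. If $A\le4$, the possibilities are as follows.
\[
\begin{array}{c|ccccccc}
(n,m)&(2,1)&(3,1)&(4,1)&(4,2)&(5,2)&(6,3)&(8,4)\\\hline
\text{left side}&0&29&58&76&192&108&-336\\
\text{right side}&0&29&102&96&192&108&384
\end{array}
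\]
If $A>4$, then $A\ge(5+\sqrt{21})/2>4.7$. Since $n=A+m^2/A$, the left side equals
\[
m^2\big(29A-45-(13-29/A)m^2\big)\le\frac{(29A-45)^2}{4(13-29/A)}<32(A-1)^2.
\]
On the other hand $f(B)\ge-30$ and $f(A)\ge33A(A-1)>32(A-1)^2+30$.
\end{proof}

\begin{prop}[Equality of Fourth Powers]\label{fourth}
Let $\pi$ and $\pi'$ be unitary cuspidal representations of $GL_2$ over a number field, with the same central character. Assume that $\pi$ is not of solvable type and that almost all Hecke polynomials of $\pi\boxtimes\tilde\pi'$ lie in $\bZ[X]$. Then $\sigma(\pi)\simeq\sigma(\pi')$.
\end{prop}

\begin{proof}
Write $t_v(\pi)=z\diag(x,x^{-1})$ and $t_v(\pi')=z\diag(x',x'^{-1})$. The numbers $A=(x+x^{-1})^2$ and $B=(x'+x'^{-1})^2$ are real and nonnegative. The Satake parameter of $\pi\boxtimes\tilde\pi'$ has eigenvalues $x^{\pm1}x'^{\pm1}$. Its trace $m$ satisfies $m^2=AB$, and the trace of its exterior square is $A+B-2$. Hence $m$ and $n=A+B$ are integers. If the eigenvalues have absolute value $1$, they are roots of unity of degree at most four by Kronecker's theorem, so their orders divide $120$. These properties persist under base change.

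We have $A=\tr t_v(\Ad\pi)+1$ and $A^2=\tr t_v(\sigma(\pi))+3\tr t_v(\Ad\pi)+2$. So (A) gives
\begin{equation}\label{mom}
\bE(A)=1,\quad\bE(A^2)=2,\quad\bE(A^3)=5,\quad\bE(A^4)=14.
\end{equation}

Suppose first that $\pi'$ is of solvable type. After base changes of degrees $2$ and $3$ we have $x'^2=\xi(v)^{\pm1}$ for a unitary Hecke character $\xi$. Where $\pi_v$ is not tempered we have $\tr t_v(\sigma(\pi))\ge5$, so these places have upper density at most $1/25$. At almost all other places $\xi(v)^{120}=1$. Hence $\xi^{120}=1$, and after further base changes of degrees $2$ and $3$ we have $\xi^5=1$.

If $\xi=1$, then $B=4$ and $A$ is the square of an integer. Then $A(A-1)(A^2-5A+5)\ge0$, but by \eqref{mom} its mean is $-1$. If $\xi$ has order $5$, put $D=\xi^2+\xi^{-2}-\xi-\xi^{-1}$. Where $\xi(v)=1$ we have $D=0$. Elsewhere $B=2+\xi+\xi^{-1}$ is irrational, and $A$ is its conjugate $2+\xi^2+\xi^{-2}$. Hence $\bE(AD)=2$. But $\bE(AD)=0$, because $\Ad\pi$ is cuspidal. Thus $\pi'$ is not of solvable type, and \eqref{mom} also holds for $B$.

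Suppose now that $\sigma(\pi)\not\simeq\sigma(\pi')$. Then also $\Ad\pi\not\simeq\Ad\pi'$, so $\bE(A^iB^j)=\bE(A^i)\bE(B^j)$ for $i,j\le2$. The left side in Lemma \ref{ineq} has mean $29\cdot4-13\cdot4-45=19$. The right side has mean $2(154-405+380-120)=18$. This is a contradiction.
\end{proof}

\begin{lemma}\label{cube}
Under the same hypotheses, $\Sym^3\pi\simeq\Sym^3(\pi'\otimes\chi)$ for a Hecke character $\chi$ with $\chi^2=1$.
\end{lemma}

\begin{proof}
Put $\sigma=\sigma(\pi)$. Both $\Sym^3\pi$ and $\Sym^3\pi'$ are cuspidal with exterior square $(\sigma\boxplus1)\otimes\omega^3$. They therefore descend to globally generic cuspidal representations $\Pi$ and $\Pi'$ of $GSp_4$ with central character $\omega^3$ \cite[\S12]{GT}. Restrict the forms in $\Pi$ and $\Pi'$ to $Sp_4$. In each restriction choose an irreducible constituent that is globally generic for one fixed Whittaker datum. Both constituents lie in the packet of $\sigma$, and each local packet has only one member that is generic for this datum. So they are isomorphic, and by multiplicity one \cite[Theorem 1.5.2]{Ar13} they are the same space of forms. It follows that $\Pi$ is the twist of $\Pi'$ by a Hecke character $\chi$ \cite[Ch.~4]{HS}. Comparing central characters gives $\chi^2=1$.
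\end{proof}

\subsection{Proof of Theorem \ref{main}}
We assume Theorem \ref{exist} and Proposition \ref{rigid}. Once $\rho$ is found, it is irreducible by (A), and assertion (1) is Lemma \ref{allplaces} below. Take $\pi$ and $\pi'$ as in (C). They live over the field $F'$, where $F'=F$ if $\eta=1$ and $F'=E$ otherwise.

Suppose both are of solvable type. Then $\tau$ corresponds to a representation $\rho$ of the Weil group with bounded solvable image. By Kronecker's theorem $\rho(\Fr_v)^{120}=1$ for almost all $v$. Over a finite extension, $\rho$ is a sum of Hecke characters, and these have order dividing $120$. So $\rho$ has finite image, and we are done.

Otherwise we may assume that $\pi$ is not of solvable type. By Proposition \ref{fourth}, neither is $\pi'$. The representation $\tau_{F'}$ is cuspidal or a sum of two cuspidal representations of $GL_2$, so it has no summand of rank one. Hence $\pi'$ is not a twist of $\pi$, and $\tau_{F'}$ is cuspidal. Take $\chi$ as in Lemma \ref{cube}. Replace $\pi'$ by $\pi'\otimes\chi$, and put
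\[
\sigma=\sigma(\pi),\qquad\tau'=\pi\boxtimes\tilde\pi'=\tau_{F'}\otimes\chi.
\]

Let $R_k$ and $R_k'$ be the $k$-th symmetric powers of $\diag(x,x^{-1})$ and $\diag(x',x'^{-1})$. Up to conjugacy $R_3=R_3'$, and so
\[
(R_1\otimes R_1')\otimes\Lambda^2R_4=R_1'\otimes R_3\otimes R_4=(R_4'\oplus R_2')\otimes R_4.
\]
Therefore
\[
L^S(s,\tau'\otimes\Lambda^2\sigma)=L^S(s,\sigma\times\sigma)\,L^S(s,\sigma\times\Ad\pi'),
\]
which has a pole at $s=1$. With the bound in (B), this shows that $(\sigma,\tau')$ is a polar pair over $F'$.

If $\pi_v$ is not tempered, then $x$ is real, and $R_3=R_3'$ forces $x'=x^{\pm1}$. The eigenvalues of $t_v(\tau')$ are then $x^2,1,1,x^{-2}$, and those of $t_v(\sigma)$ are also positive. By Proposition \ref{rigid}(2) this happens for only finitely many $v$. By part (1), $t_v(\tau')$ is conjugate to $V(s_v)$ for almost all $v$, and $s_v\in A_5$ because the determinant is $1$. So $\tau'$ is of permutation type. By Theorem \ref{exist} it corresponds to an extension $F''/F'$ with group $A_5$. If $F'=F$, the proof is complete.

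Let $F'=E$, and let $c$ generate $\Gal(E/F)$. The conjugate $\tau'^c=\tau'\otimes\chi\chi^c$ also has its Satake parameters in $V(A_5)$. For $s\in A_5$, the matrix $-V(s)$ is conjugate into $V(A_5)$ only if $s$ has order $2$. So $\chi\chi^c$ is trivial on a set of density $3/4$, and $\chi=\chi^c$. It follows that $\tau'$ is invariant under $c$ and that $F''/F$ is Galois, with group $S_5$ or $A_5\times\bZ/2$. It also follows that $\chi=\chi_0\circ N_{E/F}$ with $\chi_0^2\in\{1,\eta\}$.

Suppose $\chi_0^2=\eta$. At an inert place $v$, the matrix $t_v(\tau)$ is orthogonal of determinant $-1$, so it has the eigenvalue $1$. If $w$ lies above $v$, then $t_w(\tau')=-t_v(\tau)^2$ is not the identity. But both possible Galois groups have involutions outside $A_5$, so infinitely many such $w$ split completely in $F''$. This is a contradiction. Hence $\chi_0^2=1$, and after twisting $\tau$ by $\chi_0$ we may assume that $\tau_E=\tau'$.

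We have $\sigma^c=\sigma(\pi')=\sigma$, so $\sigma$ has two descents to $F$, which differ by $\eta$. Exactly one of them, say $\sigma_0$, has trivial central character, and it is therefore self-dual. Both $\sigma_0$ and $\tau$ are tempered almost everywhere, and
\[
L^S(s,\tau\otimes\Lambda^2\sigma_0)\,L^S(s,(\tau\otimes\eta)\otimes\Lambda^2\sigma_0)=L^S(s,\tau'\otimes\Lambda^2\sigma).
\]
So one of $(\sigma_0,\tau)$ and $(\sigma_0,\tau\otimes\eta)$ is a polar pair over $F$. Apply Proposition \ref{rigid}(1) to it. Taking determinants gives $\sgn(s_v)=\eta(v)$. Hence one of $\tau$ and $\tau\otimes\eta$ is of permutation type. Since $\tau_E$ is cuspidal, Theorem \ref{exist} applies to it. \qed

\section{Proof of the Theorem for permutation type}

\subsection{Icosahedral pairs}
Let $U$ be the irreducible representation of $A_5$ of dimension five. On elements of orders $1,2,3,5$, the characters of $V$, $U$ and $V\otimes\Lambda^2U$ are
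\[
(4,0,1,-1),\qquad(5,1,-1,0),\qquad(40,0,1,0).
\]
Let $S$ be a finite set of places containing the archimedean ones. Cuspidal representations $\sigma$ of $GL_5(\bA_F)$ and $\tau$ of $GL_4(\bA_F)$ form an \emph{icosahedral pair outside $S$} if, for each $v\notin S$, they are unramified with Satake parameters $U(s_v)$ and $V(s_v)$ for some $s_v\in A_5$.

\begin{lemma}\label{dens}
Let $\tau$ be cuspidal of permutation type, with trivial central character.
\begin{enumerate}
\item The places where $s_v$ has order $1,2,3,5$ have densities $\frac1{60},\frac14,\frac13,\frac25$.
\item $\tau$ belongs to an icosahedral pair $(\sigma,\tau)$ outside some $S$, and this pair is polar.
\item If $L/F$ is cyclic of prime degree, then $(\sigma_L,\tau_L)$ is an icosahedral pair outside the places above $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The representation $\tau$ is self-dual. One of its symmetric and exterior square $L$-functions has a simple pole at $s=1$, and the other is finite and nonzero there \cite{Sh}. So $\bE(\tr V(s_v^2))=\pm1$, with the plus sign for orthogonal type. Put $a=\tr V(s_v)$. Then $\bE(a)=0$ and $\bE(a^2)=1$. The function $\tr V(s_v^2)-a$ equals $4$ where $s_v$ has order $2$, and $0$ elsewhere. Hence $\tau$ is of orthogonal type and order $2$ has density $1/4$. The means of $1$, $a$ and $a^2$ now determine the other three densities.

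By (C) we have $\tau=\pi\boxtimes\tilde\pi'$. The eigenvalues of $\Lambda^2V(s_v)$ are $1,1,x^{\pm2},x'^{\pm2}$. Since $\Lambda^2V$ is the sum of the two three-dimensional representations of $A_5$, the number $x^2$ has the same order as $s_v$. So $\sigma=\sigma(\pi)$ has Satake parameter $U(s_v)$. By (1), $\bE((\tr U(s_v))^2)=1$, so the isobaric representation $\sigma$ is cuspidal. Also by (1), the character of $V\otimes\Lambda^2U$ has mean $1$. This gives (P2).

If $\tau\simeq\tau\otimes\chi$ with $\chi\ne1$, then $a$ vanishes on a set of density at least $1/2$, contrary to (1). So $\tau_L$ is cuspidal. Then (1) holds over $L$, and $\sigma_L$ is cuspidal by the argument just given.
\end{proof}

The central result of the paper is the following. Its proof occupies Sections 4 and 5. Call a finite place $v$ \emph{good} if $F_v$ is unramified over $\bQ_p$ and $p$ exceeds a sufficiently large absolute constant.

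\begin{prop}[Splitting Law]\label{split}
Let $(\sigma,\tau)$ be an icosahedral pair outside $S$. There is a continuous homomorphism $y:\Gal(\overline F/F)\to S_5$ with the following property. At every good place $v\notin S$ where $y$ is unramified,
\[
y(\Fr_v)=1\iff s_v=1.
\]
\end{prop}

\subsection{Proof of Theorem \ref{exist}}
Suppose first that $\eta=1$. Take $\sigma$ from Lemma \ref{dens} and $y$ from Proposition \ref{split}. Let $F_y$ be the field cut out by $y$. Its completely split primes have density $1/60$, so the image of $y$ is $A_5$.

Let $v\notin S$ be good and unramified in $F_y$, and suppose that $s_v$ has prime order $\ell$. Choose a cyclic extension $L/F$ of degree $\ell$ in which $v$ is unramified and inert, and let $w$ be the place above $v$. Proposition \ref{split} applied to $(\sigma_L,\tau_L)$ gives a homomorphism $y'$, which cuts out a Galois extension $L'/L$. With finitely many exceptions, the same primes of $L$ of degree one over $F$ split completely in $L'$ and in $LF_y$. Hence $L'=LF_y$, and in particular $y'$ is unramified at $w$.

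Now $w$ is good and $s_w=s_v^\ell=1$. So $w$ splits completely in $LF_y$, which means that $y(\Fr_v)^\ell=1$. We also know that $y(\Fr_v)\ne1$. Thus $y(\Fr_v)$ and $s_v$ have the same order for almost all $v$. Their images under $V$ are then conjugate, and we take for $K$ the field fixed by a point stabilizer.

Suppose next that $\eta\ne1$. Then $\eta$ is quadratic; let $E$ be its field. By hypothesis $\tau_E$ is cuspidal, so it corresponds to an extension $E'/E$ with group $A_5$. The set of primes that split completely in $E'$ is stable under $\Gal(E/F)$, up to a finite set. Hence $E'/F$ is Galois, with group $S_5$ or $A_5\times\bZ/2$.

At almost every inert $v$, the permutation $s_v$ is odd, and $\Fr_v^2$ has the same order as $s_v^2$. This order is $1$, $2$ or $3$. So the group has no element of order $10$ and must be $S_5$. An odd class in $S_5$ is determined by the order of its square, and an even class by its order. Therefore $\Fr_v$ is conjugate to $s_v$ for almost all $v$.

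The identity of $L$-functions follows from the next lemma. \qed

\subsection{The remaining places}
The following argument is standard; compare \cite[\S4]{DS}.

\begin{lemma}\label{allplaces}
If a unitary cuspidal representation $\tau$ and an Artin representation $\rho$ correspond at almost all places, then their complete $L$-functions agree and every $\tau_v$ is tempered.
\end{lemma}

\begin{proof}
The quotient of the two complete $L$-functions is a finite product of quotients of local factors. Since each $\tau_v$ is unitary and generic, this product has no zero or pole for $\mathrm{Re}(s)\ge1/2$. By the functional equations it has none at all. The poles of the archimedean factors lie in a horizontal strip. Those of the factors above $p$ form finitely many classes modulo $2\pi i/\log p$. It follows that $\prod_{v|p}L(s,\tau_v)=\prod_{v|p}L(s,\rho_v)$ for each $p\le\infty$.

The same holds after any solvable Galois base change. For finite $p$, choose one after which $\rho$ is unramified above $p$. Comparing degrees and poles shows that $\tau$ has become unramified and tempered above $p$. For $p=\infty$, choose a totally complex one. All the gamma factors of $\tau$ and $\tilde\tau$ are then $\Gamma_\bC(s)$, so the archimedean parameters have become trivial. Temperedness descends under base change.
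\end{proof}

\section{The splitting law I: a residual representation of $E_8$}

\subsection{Preliminaries}
Let $G$ be the split group of type $E_8$, with Lie algebra $\fg$ and Weyl group $W$. We identify roots with coroots and $G(\bC)$ with the dual group. Let $\varpi_1,\dots,\varpi_8$ be the fundamental weights in Bourbaki's numbering, and put $\lambda=\varpi_5$. The cocharacter $\lambda$ gives a grading $\fg=\bigoplus_{|j|\le5}\fg_j$ and a self-associate maximal parabolic subgroup $P=MN$, with $M$ of type $A_4+A_3$. For nilpotent orbits and Springer representations we refer to \cite[Ch.~13]{Ca}.

Deleting the fifth node of the extended diagram gives a subgroup $(SL_5\times SL_5)/\mu_5$. From it we get a surjection
\[
\iota:GL(V)\times SL(U)\to M(\bC),\qquad\dim V=4,\quad\dim U=5,
\]
whose kernel is central of order $5$. Under $\iota$ we have $\fg_0=\mathfrak{gl}(V)\oplus\mathfrak{sl}(U)$, and $\fg_1,\dots,\fg_5$ are
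\begin{equation}\label{pieces}
V\otimes\Lambda^2U,\quad\Lambda^2V\otimes U^*,\quad\Lambda^3V\otimes U,\quad\det V\otimes\Lambda^2U^*,\quad\det V\otimes V.
\end{equation}
Their dimensions are $40,30,20,10,4$. Thus $\sum_{j>0}j\dim\fg_j=220$. Also $(\lambda,\lambda)=20$.

The element $2\lambda$ is the Dynkin element of the distinguished orbit $\cO=E_8(a_7)$. This is the Richardson orbit of $P$, of dimension $208$. An element of $\fg_{\pm1}$ is called \emph{generic} if it lies in $\cO$. The generic elements of $\fg_{1}$, and those of $\fg_{-1}$, form one geometric $M$-orbit, with stabilizer $S_5$.

If $x\in\fg_{-1}$ is generic and rational over a field $k$, the Galois action on its stabilizer gives a homomorphism
\[
y_x:\Gal(\overline k/k)\to\mathrm{Aut}(S_5)=S_5,
\]
defined up to conjugacy. Since $S_5\to\mathrm{Aut}(S_5)$ is an isomorphism, $y_x$ determines the $M(k)$-orbit of $x$.

On the dual side, fix a generic $e_0\in\fg_1(\bC)$ and let $\Gamma\simeq S_5$ be its stabilizer in $M(\bC)$. The next lemma reconciles our two uses of the letters $V$ and $U$.

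\begin{lemma}\label{stab}
The group $\Gamma$ lifts uniquely to $GL(V)\times SL(U)$, and $A_5\subset\Gamma$ acts irreducibly on $V$ and on $U$.
\end{lemma}

\begin{proof}
The lift exists and is unique because $H^1(S_5,\bZ/5)=H^2(S_5,\bZ/5)=0$. A representation of $S_5$ of dimension at most five restricts to $A_5$ as a sum of irreducibles of dimensions $1$, $4$ and $5$. So a $3$-cycle has traces $a\in\{4,1\}$ on $V$ and $b\in\{5,2,-1\}$ on $U$. The map $\ad e_0:\fg_0\to\fg_1$ is a $\Gamma$-isomorphism, whence
\[
a^2+b^2-1=a(b^2-b)/2.
\]
The only solutions are $(4,5)$ and $(1,-1)$. The first would make the $3$-cycle trivial.
\end{proof}

\subsection{The residual representation}
For semisimple $t\in G(\bC)$ and a $p$-adic field $k$, let $J(t)$ be the irreducible spherical representation of $G(k)$ with Satake parameter $t$. For a polar pair put $t_v=\iota(t_v(\tau),t_v(\sigma))$. By (P1) and \eqref{pieces}, the eigenvalues of $t_v$ on $\fg$ have absolute value at most $q_v^{8/9}$ for almost all $v$.

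\begin{prop}\label{residual}
Let $(\sigma,\tau)$ be a polar pair. There is an irreducible square integrable automorphic representation $\Sigma$ of $G(\bA_F)$ with the following properties.
\begin{enumerate}
\item $\Sigma_v=J(t_vq_v^\lambda)$ for almost all $v$. If $\tau$ has trivial central character, this holds at every finite place where $\sigma$ and $\tau$ are unramified.
\item The constant term of $\Sigma$ along a proper parabolic subgroup is nonzero exactly when that subgroup is conjugate to $P$.
\item For $\varphi\in\Sigma$ and $a\in\bA_F^\times$ we have $\varphi_P(\lambda(a)g)=\xi(a)|a|^{90}\varphi_P(g)$, where $\xi$ is a fixed unitary character.
\end{enumerate}
\end{prop}

\begin{proof}
The dual of $\iota$ is an isogeny $M\to GL_4\times PGL_5$. Pull back the cusp forms in $\tau\otimes\sigma$ and choose an irreducible constituent $\Xi$. If $\tau$ has trivial central character, we may pull back along $M\to PGL_4\times PGL_5$. This map is surjective on adelic points, so $\Xi$ is then unramified wherever $\sigma$ and $\tau$ are.

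Let $E(s,\phi)$ be the Eisenstein series induced from $\Xi$ with parameter $s\lambda$. Take $\phi$ spherical outside the set $S$ of archimedean and ramified places. The constant term along $P$ is $\phi_s+M(s)\phi_s$. By Langlands' formula \cite{Sh}, $M(s)\phi_s$ is obtained by applying the local intertwining operators in $S$ and multiplying by
\[
\prod_{j=1}^5\frac{L^S(js,\Xi,\fg_j)}{L^S(1+js,\Xi,\fg_j)}.
\]
Contragredients may be ignored here by self-duality. Every factor other than $L^S(s,\Xi,\fg_1)$ is absolutely convergent near $s=1$, up to finitely many Euler factors whose quotients can be absorbed into the local operators. (In our applications (P1) holds at all places outside $S$.) The factor $L^S(s,\Xi,\fg_1)$ is unbounded by (P2). A local intertwining operator never vanishes identically at a point. So for suitable $\phi$, the function $M(s)\phi_s$ has a pole at $s=1$, and hence so does $E(s,\phi)$.

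The leading Laurent coefficient of $E(s,\phi)$ is orthogonal to the cusp forms. Its cuspidal support is on $P$, and its only exponent is $-\lambda$. It is therefore square integrable \cite[I.4.11]{MW95}. Let $\Sigma$ be an irreducible summand of the representation it generates. Then (1) and (2) hold. For (3), the normalized induction contributes $220/2$ to the exponent of $|a|$, and $-\lambda$ contributes $-20$.
\end{proof}

\subsection{Unitarity and the proof of Proposition \ref{rigid}}
Write $t=sq^\nu$, with $s$ compact and $\nu$ real and commuting with $s$. The centralizer $H$ of $s$ in $G(\bC)$ is connected; let $W_H$ be its Weyl group. Let $\bar J$ be the irreducible spherical module with central character $\nu$ for the graded Hecke algebra of $H$. Let $e$ lie in the open orbit of the centralizer of $\nu$ in $H$ on $\{X\in\mathrm{Lie}(H):[\nu,X]=X\}$. We normalize the Springer correspondence so that the trivial representation belongs to the regular orbit. We need the following results.

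\begin{enumerate}
\item[(H1)] \cite{Lu89,BM89,BM93} If $J(t)$ is unitary, so is $\bar J$. The vectors of $J(t)$ fixed by the first congruence subgroup $K_1$ form a sum $\bigoplus\rho_E$ of principal series unipotent representations of $G(\bF_q)$, where $\bigoplus E=\Ind_{W_H}^W\bar J$.
\item[(H2)] \cite{BM89,Re,BoM} As a $W_H$-module, $\bar J$ is the part of the cohomology of the Springer fibre of $e$ fixed by the component group of the centralizer of $(\nu,e)$. Hence the Springer orbit of each constituent has $e$ in its closure. For each orbit with $e$ in its closure, the representation attached to the trivial local system occurs.
\item[(H3)] (Dirac inequality \cite[\S3]{BCT}.) If $\bar J$ is unitary and contains a Springer representation of a distinguished orbit with Dynkin element $h'$, then $|\nu|\le|h'/2|$.
\item[(H4)] Complete $e$ to an $\mathfrak{sl}_2$-triple in $\mathrm{Lie}(H)$ whose members are eigenvectors of $\ad\nu$. Let $h$ be its neutral element and $\fz$ its centralizer, so that $\nu-h/2\in\fz$. If $\bar J$ is unitary, then $\nu-h/2\in[\fz,\fz]$, and its dominant conjugate takes values in $[0,1)$ on the simple roots of $\fz$. This is part of the classification of the spherical unitary dual \cite{Ta,Ba,BC}.
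\end{enumerate}

\begin{proof}[Proof of Proposition \ref{rigid}]
By Proposition \ref{residual}, $J(t_vq_v^\lambda)$ is unitary for almost all $v$.

(1) Here $s=t_v$ and $\nu=\lambda$. The element $\lambda-h/2$ acts on $\fz$ as $\lambda$ does, with integer eigenvalues. So (H4) gives $h=2\lambda$. Thus $t_v$ fixes a generic element of $\fg_1$ and is conjugate in $M(\bC)$ to some $s_v\in\Gamma$. It follows that $t_v(\tau)$ is conjugate to $\zeta V(s_v)$ with $\zeta^5=1$. Both $t_v(\tau)$ and $V(s_v)$ have determinant $\pm1$, so $\zeta=1$.

(2) Here $s=1$ and $\nu=\lambda+\mu$, where $\mu$ is orthogonal to $\lambda$ and the eigenvalues of $\ad\mu$ have absolute value at most $8/9$. So $[\nu,e]=e$ forces $e\in\fg_1\subset\overline\cO$. By (H2) and (H3) we get $|\lambda+\mu|\le|\lambda|$. Hence $\mu=0$.
\end{proof}

\subsection{The local splitting law}
Let $k$ be the completion of $F$ at a good place. Let $s\in A_5\subset\Gamma$ and $J=J(sq^\lambda)$. We take roots with respect to a maximal torus of $M(\bC)$ containing $s$.

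\begin{lemma}\label{sub}
The root system of $H$ has a Levi subsystem $\Phi_s$ with a base $\Delta_s$ on which $\lambda$ takes the value $1$. It has type
\[
A_4+A_3,\qquad A_5+2A_1,\qquad A_5+A_2,\qquad2A_4
\]
for $s$ of order $1,2,3,5$ respectively. Moreover $\Delta_s$ contains a base of a Levi subsystem $\Phi_s'$ of $E_8$ with $16$ positive roots. Its type is $A_4+A_3$ for orders $1$ and $5$, and $A_5+A_1$ for orders $2$ and $3$.
\end{lemma}

\begin{proof}
The element $e_0$ is distinguished in $\mathrm{Lie}(H)$, with Dynkin element $2\lambda$. The possible pairs $(H,e_0)$ are listed in \cite{So}.

For order $5$, $H$ has type $2A_4$ and $e_0$ is regular. Deleting an end node gives $A_4+A_3$, which is a Levi subsystem of $E_8$. This also settles order $1$.

For order $3$, $H$ has type $E_6+A_2$, and $e_0$ is $E_6(a_3)$ in the first factor and regular in the second. The orbit $E_6(a_3)$ is regular in a subalgebra $A_5+A_1$ of $E_6$. This gives $A_5+A_2$.

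For order $2$, $H$ has type $D_8$ and $e_0$ has partition $(7,5,3,1)$. In suitable coordinates $\lambda=(3,2,1,0,-1,-2;1,0)$. This gives $A_5+D_2=A_5+2A_1$.

Finally, the roots of $E_8$ orthogonal to an $A_5$ form a system $A_2+A_1$. Adjoining to $A_5$ a root of this $A_2$ gives a Levi subsystem. In the last two cases $\Delta_s$ contains such a root.
\end{proof}

For generic $x\in\fg_{-1}(k)$, define a character of $N(k)$ by $\psi_x(n)=\psi(\langle x,\log n\rangle)$. Here $\psi$ is a nontrivial additive character and $\langle\ ,\ \rangle$ is the Killing form. The choice of $\psi$ does not matter, since $\lambda(k^\times)$ rescales $x$ arbitrarily.

\begin{prop}[Local Splitting Law]\label{local}
\leavevmode
\begin{enumerate}
\item Every nilpotent orbit that supports a generalized Whittaker model of $J$ has dimension at most $208$. If $s$ has order $5$, it lies in $\overline\cO$.
\item Let $x\in\fg_{-1}(k)$ be generic, with $y_x$ unramified and $J_{N,\psi_x}\ne0$. Then $y_x(\Fr)=1$ if and only if $s=1$.
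\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{sub}, $sq^\lambda$ is the Satake parameter of an unramified character of the Levi subgroup with roots $\Phi_s'$. So $J$ is a subquotient of the corresponding degenerate principal series. By \cite{MW87}, the generalized Whittaker models of that series lie in the closure of its Richardson orbit, which has dimension $240-32=208$. Since twisted Jacquet functors are exact, (1) follows.

In the same way, $\bar J$ is a subquotient of a module induced from a spherical character of the subalgebra attached to $\Phi_s$. By (H1), every $\rho_E$ in $J^{K_1}$ satisfies
\begin{equation}\label{types}
E\subset\Ind_{W(\Phi_s)}^W1\subset\Ind_{W(\Phi_s')}^W1.
\end{equation}

Now let $x$ be as in (2). By Lang's theorem and Hensel's lemma, every class of $S_5$ is the Frobenius class of an integral element of $\fg_{-1}$ with generic reduction. So we may assume that $x$ is such an element, with reduction $\bar x$. By (1) and \cite{MW87}, the rational orbit of $x$ is maximal among those occurring in the local character expansion of $J$. By \cite[Theorem 4.5]{BM97} and the homogeneity theorem of \cite{DB}, the generalized Gelfand--Graev representation of $G(\bF_q)$ attached to $\bar x$ then has a constituent $\rho_E$ in common with $J^{K_1}$.

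By \eqref{types}, $E\otimes\sgn$ occurs in the representation induced from the sign character of a parabolic subgroup with $16$ reflections. So its $a$-invariant is at least $16$, and the unipotent support of the Alvis--Curtis dual $\rho_{E\otimes\sgn}$ has dimension at most $208$. By \cite[Theorem 11.2]{Lu92} that support is $\cO$. In other words, $E\otimes\sgn$ lies in the family $\cF$ of $\cO$.

We recall the structure of $\cF$ from \cite[4.13]{Lu84} and \cite[Ch.~13]{Ca}. It has $17$ members, each fixed by tensoring with $\sgn$. They are labelled by pairs $(b,\chi)$, with $b\in S_5$ and $\chi$ an irreducible character of the centralizer of $b$. The six members with $b=1$ are exactly the Springer representations of $\cO$. The other members have smaller Springer orbits. By \cite[Theorem 6.5(ii)]{DLM} (see also \cite[\S3.1]{DM}), the member with label $(b,\chi)$ can occur in the generalized Gelfand--Graev representation of $\bar x$ only if $b$ is conjugate to $y_x(\Fr)$. Hence
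\[
y_x(\Fr)=1\iff\text{the Springer orbit of $E$ is $\cO$}.
\]

If $s=1$, then (H2) shows that the closure of the Springer orbit of $E$ contains $\cO$. Since $E\in\cF$, the orbit is $\cO$.

If $s\ne1$, then $\Phi_s$ has $r\ge17$ positive roots. It is the root system of the centralizer of a semisimple element. By \cite[Theorem 10.7]{Lu92} (see also \cite{AA}), the Springer orbit of every constituent of $\Ind_{W(\Phi_s)}^W\sgn$ has dimension at most $240-2r\le206$. By \eqref{types}, $E=E\otimes\sgn$ is such a constituent. So its orbit is not $\cO$.
\end{proof}

\section{The splitting law II: analysis of Fourier coefficients}

Throughout this section $(\sigma,\tau)$ is an icosahedral pair outside $S$, and $\Sigma$ is given by Proposition \ref{residual}. By Lemma \ref{stab}, $\Sigma_v=J(s_vq_v^\lambda)$ for every $v\notin S$. We must show that $\Sigma$ has a nonzero Fourier coefficient along a generic element of $\fg_{-1}(F)$.

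\subsection{Preliminaries}
A \emph{Whittaker pair} is a pair $(D,f)$ of elements of $\fg(F)$ such that $\ad D$ is diagonalizable over $\bQ$ and $[D,f]=-2f$. We write $\fg^D_r$ for the eigenspaces of $\ad D$, and $\fg^f$ for the centralizer of $f$. Let $N_{D,f}$ be the unipotent group with Lie algebra $\fg^D_{>1}\oplus(\fg^D_1\cap\fg^f)$. Fix a nontrivial character $\psi$ of $F\backslash\bA_F$ and put
\[
\cW_{D,f}\varphi(g)=\int_{N_{D,f}(F)\backslash N_{D,f}(\bA_F)}\varphi(ng)\,\psi(\langle f,\log n\rangle)^{-1}\,dn.
\]
We say that $f$ \emph{occurs} if $\cW_{D,f}$ is nonzero on $\Sigma$ for some $D$. It is then nonzero when $D$ is a neutral element for $f$ \cite[Theorem C]{GGS}. We call $f$ \emph{maximal} if it occurs and no element with an orbit of larger dimension occurs. For maximal $f$, \cite[Theorem B]{GGKPS} gives the following.
\begin{enumerate}
\item[(W1)] $\cW_{D,f}$ is nonzero on $\Sigma$ for every Whittaker pair $(D,f)$.
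\item[(W2)] Let $(D,f)$ and $(D',f)$ be Whittaker pairs with $[D,D']=0$, $\fg^D_1=\fg^{D'}_1=0$ and $\fg^f\cap\fg^D_{\ge1}=0$. Then
\[
\cW_{D,f}\varphi(g)=\int_{\exp\fv(\bA_F)}\cW_{D',f}\varphi(ug)\,du,\qquad\fv=\fg^D_{>1}\cap\fg^{D'}_{<1}.
\]
\end{enumerate}

\subsection{The orbit of the constant term}
Let $f_0$ be a regular nilpotent element of $\fg_0(F)$. Its orbit in $\fg$ is $A_4+A_3$, of dimension $200$.

\begin{lemma}\label{raise}
The element $f_0$ occurs but is not maximal.
\end{lemma}

\begin{proof}
Let $h\in\fg_0(F)$ be a neutral element for $f_0$. Put $D_\pm=h\pm T\lambda$, with $T$ large. Then $\cW_{D_+,f_0}\varphi$ is a Whittaker coefficient of $\varphi_P$. Cusp forms on $M$ are generic, and all generic characters are conjugate under $M(F)$. So $f_0$ occurs.

By Proposition \ref{residual}(3), left translation by $\lambda(a)$ multiplies $\cW_{D_+,f_0}\varphi$ by a character of absolute value $|a|^{90}$. The longest element of $W$ takes $P$ to its opposite and $\lambda$ to $-\lambda$. So for $\cW_{D_-,f_0}\varphi$ the absolute value is $|a|^{-90}$.

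Suppose that $f_0$ is maximal. Put $D=h+\epsilon\lambda$, with $\epsilon>0$ small and rational. By (W1), $\cW_{D,f_0}\neq0$. We can apply (W2) with $D'=D_+$ and with $D'=D_-$. The corresponding spaces $\fv$ are
\[
\fv_+=\bigoplus_{j>0}\fg_{-j}\cap\fg^h_{\ge2},\qquad\fv_-=\bigoplus_{j>0}\fg_j\cap\fg^h_{\ge1}.
\]
Changing variables in the two integrals gives two formulas for the action of $\lambda(a)$ on $\cW_{D,f_0}\varphi$. Comparing them, we get
\begin{equation}\label{balance}
90+\tr(\ad\lambda|\fv_+)=-90+\tr(\ad\lambda|\fv_-).
\end{equation}

In an irreducible $\mathfrak{sl}_2$-module of dimension $d$, the number of weights $\ge1$ plus the number of weights $\ge2$ is $d-1$. The triple of $f_0$ acts irreducibly on $V$ and on $U$. So by \eqref{pieces} the modules $\fg_j\simeq\fg_{-j}$ have $7,6,4,2,1$ irreducible summands for $j=1,\dots,5$. Hence
\[
\tr(\ad\lambda|\fv_-)-\tr(\ad\lambda|\fv_+)=220-(7+12+12+8+5)=176.
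\]
But \eqref{balance} requires this to be $180$.
\end{proof}

\subsection{Removing the intermediate orbits}
There are five orbits with dimension strictly between $200$ and $208$ \cite[\S13.1]{Ca}. The table lists the Dynkin element $h$ of each, and the type of the identity component $C$ of the centralizer of its triple. The last column is read off from the six highest roots.
\[
\begin{array}{l|l|c|c}
\text{orbit}&h&C&\dim\fg^h_9\\\hline
E_7(a_5)&\varpi_4+\varpi_6&A_1&2\\
E_6(a_3)+A_1&\varpi_1+\varpi_5+\varpi_7&A_1&2\\
D_5(a_1)+A_2&\varpi_3+\varpi_6+\varpi_8&A_1&2\\
D_6(a_2)&\varpi_2+\varpi_3+\varpi_7&2A_1&4\\
A_5+A_1&\varpi_1+\varpi_4+\varpi_8&2A_1&4
\end{array}
\]

\begin{lemma}\label{iso}
For every $F$-rational triple of one of these types, $C$ is isotropic over $F$.
\end{lemma}

\begin{proof}
The triple is even in its Bala--Carter Levi subgroup, whose centre is connected. So $h(-1)$ lies in that centre, and hence in $C$. It acts as $-1$ on $\fg^h_9$. In the first three cases the semisimple group $C$ thus acts nontrivially on a two-dimensional $F$-space. It maps onto $SL_2$ and is isotropic.

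In the last two cases we first work over $\overline F$. The triple lies in a subalgebra $E_7$ that commutes with a root subgroup $SL_2$. This $SL_2$ has Dynkin index one, so it is one of the two factors of $C$. We have $\fg=\mathfrak e_7\oplus\mathfrak{sl}_2\oplus(56\otimes2)$. The representation $56$ restricts to $D_6$ as $12\oplus12\oplus32$, and to $A_5+A_2$ as $(6\otimes3)\oplus(6\otimes3)^*\oplus\Lambda^36$. In both cases $h$ has the eigenvalue $9$ exactly once, on the last summand.

Under this factor, $\fg^h_9$ is therefore the sum of the standard representation and a trivial plane. Since $h(-1)$ acts as $-1$, the other factor of $C$ acts on that plane by its standard representation. Thus $\fg^h_9$ is geometrically a sum of two inequivalent planes, one for each factor. Over $F$, the commutant of $C$ is a quadratic \'etale algebra $F_1$, and $\fg^h_9$ is free of rank two over it. So $C$ maps onto $\mathrm{Res}_{F_1/F}SL_2$ and is isotropic.
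\end{proof}

\begin{lemma}\label{middle}
No element of these five orbits is maximal.
\end{lemma}

\begin{proof}
Suppose that $f$ is maximal and of one of these types, and complete it to a rational triple. By Lemma \ref{iso}, $C$ has a nontrivial cocharacter $\mu$ defined over $F$. Let $Q$ be the proper parabolic subgroup that $\mu$ defines. For $T$ large, the coefficient $\cW_{h+T\mu,f}$ factors through the constant term along $Q$. It is nonzero by (W1). By Proposition \ref{residual}(2), $Q$ is conjugate to $P$. But $f$ lies in a Levi subalgebra of $Q$, so its orbit lies in the closure of $A_4+A_3$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{split}}
Let $x$ be maximal. By Lemma \ref{raise} its orbit has dimension greater than $200$. By Lemma \ref{middle} the dimension is at least $208$.

A nonzero Fourier coefficient gives a nonzero generalized Whittaker model at every finite place. By Lemma \ref{dens} there is a good place $v\notin S$ where $s_v$ has order $5$. Proposition \ref{local}(1) at this place shows that $x\in\overline\cO$. Hence $x\in\cO$.

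After conjugating by $G(F)$ we may assume that $2\lambda$ is a neutral element for $x$. Then $x$ is a generic element of $\fg_{-1}(F)$ and $N_{2\lambda,x}=N$. So $(\Sigma_v)_{N,\psi_x}\ne0$ for every finite $v$. Put $y=y_x$. At each good place $v\notin S$ where $y$ is unramified, Proposition \ref{local}(2) shows that $y(\Fr_v)=1$ if and only if $s_v=1$. This proves Proposition \ref{split}, and with it Theorems \ref{exist} and \ref{main}. \qed

\end{document}
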